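\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prob*}{Open problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\Ll}{\mathfrak{l}}
\newcommand{\Lm}{\mathfrak{m}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ov}{\overline}
\renewcommand{\phi}{\varphi}

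\begin{document}

\title[Bounds in Ado's theorem]{Subexponential and superpolynomial bounds for faithful Lie algebra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex Lie algebra of dimension $n$ has a faithful module of dimension at most $\exp(Cn^{3/4})$. The general bounds known before were exponential. We also prove that there is no polynomial bound: for all large $n$, some nilpotent Lie algebra of dimension $n$ has no faithful module of dimension less than $n^{(\log_2 n)/300}$. For nilpotency class $c\le \log_2 n$ the worst case is $n^{\Theta(c)}$.
\end{abstract}

\maketitle

\section{Introduction}

By Ado's theorem, a finite-dimensional complex Lie algebra $\Lg$ has a faithful module of finite dimension. The least such dimension is called $\mu(\Lg)$. The basic quantitative question is how fast $\mu(\Lg)$ can grow with $n=\dim(\Lg)$. A positive answer to Milnor's question \cite{MIL} on affine structures would have given $\mu(\Lg)\le n+1$ for solvable $\Lg$. This inequality fails for certain nilpotent Lie algebras of dimension $11$ and $10$, see \cite{BEN}, \cite{BU5}. To our knowledge, however, not even a linear bound has been ruled out so far.

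The known upper bounds go back to Birkhoff \cite{BIR} and use quotients of the universal enveloping algebra. For nilpotent $\Lg$ of class $c$, de Graaf \cite{GRA} proved $\mu(\Lg)\le\binom{n+c}{c}$, and Burde \cite{BU7} proved $\mu(\Lg)\le \frac{3}{\sqrt n}2^n$. Burde and Moens \cite[Proposition 4.3]{BM} extended the latter bound to all Lie algebras, in the form
\[
\mu(\Lg)\le \mu(\Lg/\Ln)+\frac{3}{\sqrt r}\,2^r,
\]
where $\Ln$ is the nilradical and $r\ge 1$ is the dimension of the solvable radical. Moens \cite{MOE} later obtained better estimates under the assumption that the radical contains a nilpotent ideal of $\Lg$ of small class and small codimension. For one family of filiform Lie algebras, the computations in \cite{BEG} suggest polynomial growth.

We prove two results. The first one, theorem \ref{upper}, replaces the exponential bound of \cite{BM} by
\[
\mu(\Lg)\le \mu(\Lg/\Ln)+\exp(Cr^{3/4}),
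\]
with an absolute constant $C$ and no assumption on $\Lg$. The second one, theorem \ref{lower}, shows that Ado's theorem admits no polynomial bound. For large $n$ and $1\le c\le\log_2 n$ it provides a nilpotent Lie algebra $\Lg$ of dimension $n$ and class at most $c$ with
\[
\mu(\Lg)\ge n^{c/300}.
\]
Thus the exponent in de Graaf's bound is optimal up to a constant factor throughout this range, and $\mu(\Lg)$ can be as large as $n^{(\log_2 n)/300}$. For unrestricted class a gap remains between the two results. Both are asymptotic, and they do not improve the special estimates of \cite{BM} for filiform Lie algebras.

Section 2 collects notation and some known facts. In section 3 we show, by means of geometric invariant theory, that every nilpotent Lie algebra has characteristic ideals of the kind assumed in \cite{MOE}. They yield a filtration to which the quotient construction of \cite{BIR}, \cite{BM} applies. In section 4 we study central extensions of matrix Lie algebras over a truncated quantum torus, and obtain an obstruction to small modules from cyclic homology. Sections 3 and 4 are independent of each other. The two theorems are deduced in section 5, together with a consequence for nilpotent groups.

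\section{Definitions and basic properties}

Lie algebras are complex and of finite dimension. We will use without comment that $\mu(\Lh)\le\mu(\Lg)$ for a subalgebra $\Lh\subseteq\Lg$, that $\mu(\Lg\oplus\Lh)\le\mu(\Lg)+\mu(\Lh)$, and that $\mu(\Lg)\ge\sqrt{\dim(\Lg)}$.

\begin{defi}
Let a Lie algebra $\Lm$ act nilpotently on a finite-dimensional space $V$. We write $\ell(\Lm,V)$ for the least $j\ge 0$ such that every product of $j$ elements of $\Lm$ acts as zero on $V$.
\end{defi}

Clearly $\ell(\Lm,V)\le\dim(V)$, and $\ell(\Lm,V)\le \ell(\Lm,V')+\ell(\Lm,V/V')$ for a submodule $V'$.

For operators on a Hermitian space we use the inner product $\tr(XY^*)$ and the associated norm $\|X\|$. The following identity is familiar from the theory of hyponormal operators, compare \cite{BS}.

\begin{lem}\label{trace}
Let $A_a$ be finitely many operators on a finite-dimensional Hermitian space, and let $P$ be the orthogonal projection onto a common invariant subspace. Then
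\[
\tr\Bigl(P\sum_a[A_a,A_a^*]\Bigr)=\sum_a\|(1-P)A_a^*P\|^2 .
\]
\end{lem}

\begin{proof}
We have $\tr(P[A_a,A_a^*])=\|A_a^*P\|^2-\|A_aP\|^2$, and $\|A_aP\|=\|PA_aP\|=\|PA_a^*P\|$.
\end{proof}

We also need the theory of optimal cocharacters. Part (1) below is due to Kempf \cite{KEM}, and part (2) to Kirwan \cite[\S 12]{KIR} and Ness \cite{NES}. Rational cocharacters are regarded as elements of the Lie algebra.

\begin{prop}\label{git}
Let $G$ be a connected complex reductive group. Fix an invariant symmetric bilinear form on its Lie algebra which is rational and positive definite on the cocharacters of a maximal torus. Let $w\ne 0$ be a vector in a finite-dimensional rational $G$-module with $0\in\ov{Gw}$.
\begin{itemize}
\item[(1)] Among the rational cocharacters for which all components of $w$ have weight at least $1$, there is one of least norm, say $\la$. The parabolic subgroup of $\la$ contains the stabilizer of $w$.
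\item[(2)] Let $w_1$ be the component of $w$ of weight $1$. Let $Z^\perp$ be the connected subgroup of the centralizer of $\la$ whose Lie algebra is the orthogonal complement of $\la$. Then $0\notin\ov{Z^\perp w_1}$.
\end{itemize}
\end{prop}

\section{Small quotients of the universal enveloping algebra}

\subsection{Almost commuting operators}
We begin with an estimate for an orthogonal family of operators which shift a grading.

\begin{lem}\label{almost}
Let $H$ be a Hermitian operator on a Hermitian space $V$ with $\dim(V)\le N$, and let $\al,\eta>0$. Let $X_a$ be finitely many pairwise orthogonal operators on $V$ with
\[
\|X_a\|^2\le\al,\qquad [H,X_a]=w_aX_a,\qquad \eta\le w_a\le 1 .
\]
Put $\de=\sum_{a,b}\|[X_a^*,X_b]\|^2$. Then
\[
\Bigl(\sum_a\|X_a\|^2\Bigr)^2\le 8N\de+24\,\eta^{-1}\al N^{3/2}\de^{1/2}.
\]
\end{lem}

\begin{proof}
Put $Q=\sum X_a^*X_a$, $Q'=\sum X_aX_a^*$ and $M=Q'-Q$. These operators commute with $H$. Expanding the commutators gives
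\begin{equation}\label{bochner}
\de=\sum_{a,b}\|[X_a,X_b]\|^2+\|M\|^2 .
\end{equation}
After replacing $(X_a,H)$ by $(X_a^*,-H)$ if necessary, we may assume that $\Lambda:=\|Q\|\ge\|Q'\|$. We may also assume $\Lambda>0$. Let $\gamma=\Lambda/(2\sqrt N)$, and let $\Pi$ be the spectral projection of $Q$ for $[\gamma,\infty)$. We will bound
\[
Z=\sum_{a,b}\tr(\Pi X_a^*X_bX_aX_b^*)
\]
from below and from above.

First we write
\[
Z=\tr(\Pi Q^2)+\tr(\Pi QM)+\sum_{a,b}\tr([X_b,X_a]X_b^*\Pi X_a^*).
\]
Here $\tr(\Pi Q^2)\ge\Lambda^2-N\gamma^2$, and $\sum_{a,b}\|X_a\Pi X_b\|^2=\tr(\Pi Q\Pi Q')\le\Lambda^2$. The Cauchy--Schwarz inequality and \eqref{bochner} yield
\begin{equation}\label{Zlow}
|Z|\ge\tfrac34\Lambda^2-2\Lambda\sqrt\de .
\end{equation}

Now consider on $V\otimes V$ the flip $\tau$ and the operators
\[
T=\sum_aX_a\otimes X_a^*,\qquad Y=H\otimes1-1\otimes H .
\]
Then $Z=\tr((\Pi\otimes 1)T^*T\tau)$. The flip changes the sign of the eigenvalues of $Y$, and the summands of $T^*T$ shift them by $2(w_b-w_a)\in[-2,2]$. Hence only eigenvectors of $Y$ with eigenvalue in $[-1,1]$ contribute to this trace. Let $\chi$ be the product of $\Pi\otimes1$ and the spectral projection of $Y$ for $[-1,1]$; the two factors commute. Since $T\tau=\tau T^*$, we obtain
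\begin{equation}\label{Zup}
|Z|=|\tr(\chi T^*\tau T^*\chi)|\le\|T\chi\|\,\|T^*\chi\| .
\end{equation}

To estimate the right side we use a positive commutator. Let $R=\sum R_a\otimes R_a^*$ be either $T$ or $T^*$, with $R_a=X_a$ or $R_a=X_a^*$ accordingly. Put $x_d=X_d\otimes 1$, $f(y)=\max(-2,\min(2,y))$ and $F=f(Y)$. Then $Fx_d=x_df(Y+w_d)$, and $x_d^*x_d$ commutes with $Y$. Therefore
\[
\sum_dx_d^*[F,x_d]=\sum_dx_d^*x_d\bigl(f(Y+w_d)-f(Y)\bigr)\ge\eta\gamma\chi .
\]
Multiplying by $R^*R$ and taking traces we get
\begin{align*}
\eta\gamma\|R\chi\|^2&\le\sum_d\tr\bigl(F[x_d,R^*Rx_d^*]\bigr)\\
&=\sum_d\tr\bigl(F[x_d,R^*]Rx_d^*\bigr)+\sum_d\tr\bigl(f(Y+w_d)(Rx_d)^*[x_d,R]\bigr)\\
&\qquad+\tr\bigl(R^*R(M\otimes1)F\bigr).
\end{align*}
By orthogonality, $\|\sum_aA_a\otimes X_a\|^2\le\al\sum_a\|A_a\|^2$ for arbitrary operators $A_a$, and likewise with $X_a^*$ in place of $X_a$. Hence $\sum_d\|[x_d,R]\|^2$ and $\sum_d\|[x_d,R^*]\|^2$ are at most $\al\de$, while $\sum_d\|Rx_d\|^2$ and $\sum_d\|Rx_d^*\|^2$ are at most $\al\Lambda^2$. As $|f|\le2$, each of the first two sums has absolute value at most $2\al\Lambda\sqrt\de$. Since $M\otimes1$ commutes with $F$, the last term is at most
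\[
2\tr\bigl(R^*R(|M|\otimes 1)\bigr)\le2\al\sum_a\tr(R_a^*R_a|M|)\le2\al\Lambda\sqrt\de .
\]
Thus $\|R\chi\|^2\le12\eta^{-1}\al\sqrt{N\de}$. We combine this with \eqref{Zlow}, \eqref{Zup} and $2\Lambda\sqrt\de\le\Lambda^2/4+4\de$, and find
\[
\Lambda^2\le8\de+24\eta^{-1}\al\sqrt{N\de}.
\]
The claim follows because $(\tr Q)^2\le N\Lambda^2$.
\end{proof}

\subsection{Ideals of small codimension}
In this subsection $\La$ is a Lie algebra, $V$ is an $\La$-module, and $\Lm$ is an ideal of $\La$ acting nilpotently on $V$. We fix real numbers $n\ge1$ and $N>0$ with $\dim(\Lm)\le n$ and $\dim(V)\le N$.

\begin{lem}\label{step}
There is an absolute constant $K_1$ with the following property. Suppose that $\ell(\Lm,V)\le c$ and $n\le Nc$. Then there are an ideal $\Lm'\subseteq\Lm$ of $\La$ and $\La$-submodules $V''\subseteq V'\subseteq V$ such that
\begin{gather*}
\dim(\Lm/\Lm')\le K_1(N^2n/c)^{1/3},\qquad \ell(\Lm',V'/V'')\le c/8+1,\\
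\dim(V/V')+\dim(V'')\le N/64 .
\end{gather*}
\end{lem}

\begin{proof}
Put $\eta=2^{-17}$, and fix $K_0$ with $32K_0^{-1}+48\eta^{-1}K_0^{-3/2}\le\eta^2$. Choose $s$ between $K_0(N^2n/c)^{1/3}$ and twice this number such that $\al=Nc^2/s$ is rational. Note that $s\ge K_0n/c$, because $n\le Nc$.

We regard the action as a vector $\rho\in\Lm^*\otimes\End(V)$, and may assume $\rho\ne0$. We apply proposition \ref{git} to $G=GL(\Lm^*)\times GL(V)$ and the quadratic form $\al\tr(\Xi^2)+\tr(H^2)$ on pairs $(\Xi,H)$. This is possible because all nonzero scalars occur in the action of $G$. Let $\la=(\Xi,H)$ be optimal. A competing cocharacter is given by $\Xi=0$ together with a grading which splits the filtration $V\supseteq\Lm V\supseteq\Lm(\Lm V)\supseteq\cdots$. Hence
\begin{equation}\label{energy}
\al\tr(\Xi^2)+\tr(H^2)\le Nc^2 .
\end{equation}
Let $\Lm'$ be the sum of the eigenspaces of the transpose of $\Xi$ with eigenvalue at most $1/2$. Let $V'$ and $V''$ be the sums of the eigenspaces of $H$ with eigenvalue $\ge -c/32$ and $>c/32$ respectively. The one-parameter subgroups of $G$ defined by elements of $\La$ fix $\rho$. So they lie in the parabolic subgroup of $\la$, and $\Lm'$, $V'$, $V''$ are $\La$-invariant. By \eqref{energy} we have $\dim(\Lm/\Lm')\le4s$. All components of $\rho$ have weight at least $1$, so that $\Lm'$ raises the eigenvalues of $H$ by at least $1/2$. This gives $\ell(\Lm',V'/V'')\le c/8+1$. The remaining assertion will follow from
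\begin{equation}\label{goal}
\tr(H^2)\le2\eta Nc^2,
\end{equation}
since then at most $2^{11}\eta N=N/64$ eigenvalues of $H$ exceed $c/32$ in absolute value.

Choose Hermitian products for which $\Xi$ and $H$ are Hermitian. Let $\rho_1$ be the component of $\rho$ of weight $1$, and let $\rho'\ne0$ be a vector of least norm in $\ov{Z^\perp\rho_1}$. It has weight $1$. The linear form $\nu\mapsto\langle\nu\rho',\rho'\rangle$ on the Lie algebra of $G$ vanishes on the eigenspaces of $\ad(\la)$ with nonzero eigenvalue. By minimality it also vanishes on the Lie algebra of $Z^\perp$. After rescaling $\rho'$ it is therefore equal to the scalar product with $\la$. Write $\rho'=\sum e_a\otimes X_a$, where $(e_a)$ is an orthonormal basis of $\Lm^*$ with $\Xi e_a=\xi_ae_a$, and put $w_a=1-\xi_a$. Then the $X_a$ are pairwise orthogonal, and
\begin{equation}\label{moment}
\|X_a\|^2=\al\xi_a,\qquad [H,X_a]=w_aX_a,\qquad\sum_a[X_a,X_a^*]=H .
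\end{equation}
In particular $w_a\le1$. Moreover
\begin{equation}\label{sums}
\tr(H^2)=\sum_aw_a\|X_a\|^2,\qquad \sum_a\|X_a\|^2=\al\tr(\Xi^2)+\tr(H^2)\le Nc^2 .
\end{equation}

Let $\Ll$ be the Lie algebra generated by the $X_a$. Consider the linear maps $\Lm\to\End(V)$ whose image lies in a Lie subalgebra $\Lh$ with $\dim(\Lh)=\dim\rho(\Lm)$ and $\ell(\Lh,V)\le c$. They form a $G$-stable set, which is closed because Grassmannians are complete. It contains $\rho$, and hence $\rho'\in\ov{G\rho}$. Thus $\dim(\Ll)\le n$ and $\ell(\Ll,V)\le c$.

An eigenvector of $H$ with eigenvalue $u$ generates an $H$-stable $\Ll$-submodule on which all eigenvalues are at most $u+c$. The trace of $H$ on this submodule is nonnegative by lemma \ref{trace} and \eqref{moment}. Hence $u\ge-c$. The same argument for $X_a^*$ and $-H$ gives $u\le c$.

Let $I$ be the set of indices with $w_a\ge\eta$. For $a\in I$ we have $\|X_a\|^2\le\al$. Put $Y_{ab}=[X_a^*,X_b]$ and $\de=\sum_{a,b\in I}\|Y_{ab}\|^2$, and let $P$ be the orthogonal projection of $\End(V)$ onto $\Ll$. As $\tr(xy)=0$ for $x,y\in\Ll$, the space $\Ll$ is orthogonal to its space of adjoints. Since $Y_{ab}^*=Y_{ba}$, this implies $\|PY_{ab}\|^2+\|PY_{ba}\|^2\le\|Y_{ab}\|^2$. We now apply lemma \ref{trace} to the operators $\ad(X_a)$ on $\End(V)$, and obtain
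\begin{align*}
\de\le2\sum_{a,b\in I}\|(1-P)Y_{ab}\|^2&\le2\al\sum_a\|(1-P)\ad(X_a^*)P\|^2\\
&=2\al\tr(P\ad(H))\le4\al nc .
\end{align*}
Lemma \ref{almost} for the family $(X_a)_{a\in I}$ gives
\[
\Bigl(\frac1{Nc^2}\sum_{a\in I}\|X_a\|^2\Bigr)^2\le\frac{32n}{cs}+\frac{48}{\eta}\Bigl(\frac{N^2n}{cs^3}\Bigr)^{1/2}\le\eta^2 .
\]
So the indices in $I$ contribute at most $\eta Nc^2$ to the first sum in \eqref{sums}. The other indices have $w_a<\eta$, and contribute at most $\eta Nc^2$ as well. This proves \eqref{goal}, and the lemma holds with $K_1=8K_0$.
\end{proof}

\begin{prop}\label{ideal}
There is an absolute constant $K$ such that, for every real $k$ with $k^3\ge Nn$, some ideal $\Lm'\subseteq\Lm$ of $\La$ satisfies
\[
\ell(\Lm',V)\le k,\qquad\dim(\Lm/\Lm')\le K(N^2n/k)^{1/3}.
\]
\end{prop}

\begin{proof}
Put $K=\max(16,10K_1)$ and $\sigma=(N^2n/k)^{1/3}$. We use induction on the least integer $j\ge0$ with $N\le2^jk$. If $N\le k$ we take $\Lm'=\Lm$. Assume $N>k$. Then $1\le n<k^2<Nk$ and $\sigma\ge1$. If $k<4$, then $n<16$ and we take $\Lm'=0$.

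Let $k\ge4$. The induction hypothesis for $(N,2k)$ gives an ideal $\Lm_1\subseteq\Lm$ with $\ell(\Lm_1,V)\le2k$. Lemma \ref{step} with $c=2k$ gives $\Lm_2\subseteq\Lm_1$ and $V''\subseteq V'$ with $\ell(\Lm_2,V'/V'')\le k/4+1\le k/2$. Since $(k/4)^3\ge nN/64$, the induction hypothesis for $(N/64,k/4)$ applies to $\Lm_2$ and the module $V/V'\oplus V''$. It yields $\Lm'\subseteq\Lm_2$ such that $\ell(\Lm',V/V')$ and $\ell(\Lm',V'')$ are at most $k/4$. Hence $\ell(\Lm',V)\le k$, and
\[
\dim(\Lm/\Lm')\le(2^{-1/3}K+K_1+2^{-10/3}K)\sigma\le K\sigma . \qedhere
\]
\end{proof}

\begin{rem}
Take $\La=\Lm=V$ nilpotent of dimension $n$, and $k=n^{3/4}$. We obtain an ideal whose class and codimension are both $O(n^{3/4})$. In the terminology of \cite{MOE}, the nil-defect of a nilpotent Lie algebra is $O(n^{3/4})$. The main theorem of \cite{MOE} then gives $\log\mu=O(n^{3/4}\log n)$. Below we remove the logarithm by using several ideals at once.
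\end{rem}

\subsection{The faithful quotient}
Let $\Ln$ be a nilpotent Lie algebra. As in \cite[\S3.2]{BM}, the Lie algebra $\Der(\Ln)\ltimes\Ln$ acts on $U(\Ln)$ by $(D,x).Y=D(Y)+xY$. If $W$ is a submodule with $W\cap\Ln=0$, then $U(\Ln)/W$ is faithful, as one sees by acting first on $1$ and then on $\Ln$.

\begin{prop}\label{quot}
There is an absolute constant $C$ such that
\[
\mu(\Der(\Ln)\ltimes\Ln)\le\exp(Cn^{3/4})
\]
for every nilpotent Lie algebra $\Ln$ of dimension $n\ge1$.
\end{prop}

\begin{proof}
Put $k=n^{3/4}$. Let $p\le0$ and $q\ge0$ be the least integers with $2^pk\ge n^{2/3}$ and $2^qk\ge n$. We apply proposition \ref{ideal} to $\La=\Der(\Ln)\ltimes\Ln$ and $\Lm=V=\Ln$. For $p\le i\le q$ it provides $\Der(\Ln)$-invariant ideals $\Lm_i$ of $\Ln$ with
\[
\ell(\Lm_i,\Ln)\le2^ik,\qquad\dim(\Ln/\Lm_i)\le K2^{-i/3}k ,
\]
and we may take $\Lm_q=\Ln$. Define weights $w_i=2^{-i/2}$ for $i\le0$ and $w_i=4^{-i}$ for $i\ge0$. For real $u>0$ let $\Ln^{[u]}$ be the span of all brackets
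\[
[y_1,[y_2,\ldots,[y_{h-1},y_h]\ldots]],\qquad h\ge1,\quad y_s\in\Lm_{i_s},\quad\sum_sw_{i_s}\ge u .
\]
These spaces are $\Der(\Ln)$-invariant, and $[\Ln^{[u]},\Ln^{[u']}]\subseteq\Ln^{[u+u']}$ by the Jacobi identity. In a nonzero bracket at most $2^ik$ entries lie in the ideal $\Lm_i$. Since $\sum_i2^iw_i\le5$, we have $\Ln^{[u]}=0$ for $u>5k$.

Let $x_1,\ldots,x_n$ be a basis adapted to this filtration, and let $o_j$ be the largest $u$ with $x_j\in\Ln^{[u]}$. The order of a product of basis elements is the sum of the corresponding $o_j$. Neither reordering a product nor applying a derivation produces terms of smaller order. Hence the standard monomials of order greater than $5k$ span a submodule $W$ of $U(\Ln)$, and $W\cap\Ln=0$. The faithful module $U(\Ln)/W$ has dimension
\[
\#\Bigl\{a\in\Z_{\ge0}^n\Bigm|\sum_ja_jo_j\le5k\Bigr\}\le e^{5k}\prod_{j=1}^n(1-e^{-o_j})^{-1}.
\]
All $o_j$ are at least $w_q$, and at most $\dim(\Ln/\Lm_i)$ of them are less than $w_i$. With the decreasing function $g(w)=-\log(1-e^{-w})$ we obtain
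\[
\log\dim(U(\Ln)/W)\le5k+Kk\sum_{i\in\Z}2^{-i/3}g(w_{i+1})+n\,g(w_p).
\]
The series converges, because $g(w_i)=O(i)$ for $i\to\infty$ and $g(w)\le2e^{-w}$ for $w\ge1$. The last term is bounded, because $w_p\ge n^{1/24}/2$.
\end{proof}

\section{Central extensions of matrix Lie algebras}

\subsection{A truncated quantum torus}
Fix an integer $m\ge1$. Let $\pi$ be the standard symplectic form on $E=\C^{4m}$, and write $|v|=\sum|v_i|$ for $v\in\Z^{4m}$. In the Laurent polynomial ring $L=\C[t^{\pm1},x_1^{\pm1},\ldots,x_{4m}^{\pm1}]$ let $R$ be the subalgebra spanned by the monomials $t^kx^v$ with $|v|\le k$. We call $k$ the \emph{weight} of the monomial. On the completion of $R$ with respect to the weight, the formula
\[
t^kx^v*t^lx^w=e^{t\pi(v,w)}\,t^{k+l}x^{v+w}
\]
defines an associative product. If the $x$-exponents of some monomials add up to zero, then their $*$-product is invariant under cyclic permutations, because $\pi(v,-v)=0$.

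Let $A^+=\C1\oplus A$ be the quotient of this algebra by the terms of weight greater than $5m$, where $A$ is spanned by the monomials of positive weight. We write the product of $A^+$ by juxtaposition. A monomial of weight $k$ in $R$ is an ordinary product of $k$ factors taken from the $8m+1$ elements $t$, $tx_i^{\pm1}$. Hence
\[
\dim(A^+)\le\binom{13m+1}{5m}\le2^{13m}.
\]
Define a bilinear form on $A^+$ by
\[
\om(t^kx^v,t^lx^w)=\begin{cases}w_1&\text{if $k+l=5m$ and $v+w=0$,}\\0&\text{otherwise.}\end{cases}
\]
It is alternating, and it satisfies $\om(1,a)=0$ and
\begin{equation}\label{cyc}
\om(a_1a_2,a_3)+\om(a_2a_3,a_1)+\om(a_3a_1,a_2)=0 .
\end{equation}
Indeed, for monomials the left side is the coefficient of $t^{5m}x^0$ in $a_1a_2a_3$, multiplied by the sum of the three exponents of $x_1$.

By \eqref{cyc}, as in \cite{KL}, the brackets
\[
[e_{ij}(a),e_{kl}(a')]=\de_{jk}e_{il}(aa')-\de_{li}e_{kj}(a'a)+\de_{jk}\de_{li}\,\om(a,a')z
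\]
define a central extension $\Lg\Ll_N(A^+)\oplus\C z$ of $\Lg\Ll_N(A^+)$.

\begin{defi}
For $N\ge3m$ let $\Lg_{m,N}$ be the subalgebra spanned by $z$, by $\Lg\Ll_N(A)$, and by the elements $e_{kj}(1)$ with $j\le2m<k$.
\end{defi}

\begin{lem}\label{size}
The Lie algebra $\Lg_{m,N}$ has rational structure constants and dimension at most $2^{13m}N^2$. It is nilpotent of class at most $10m+1$.
\end{lem}

\begin{proof}
The first two claims are clear. Put $\epsilon_i=0$ for $i\le2m$ and $\epsilon_i=1$ otherwise. Give $e_{ij}(t^kx^v)$ the degree $2k+\epsilon_i-\epsilon_j$, and $z$ the degree $10m$. All basis elements of $\Lg_{m,N}$ have degree between $1$ and $10m+1$. A bracket of elements of degrees $d$ and $d'$ involves only degrees at least $d+d'$.
\end{proof}

\subsection{Hochschild chains}
We refer to \cite{LOD} for Hochschild homology. On the normalized chains $a_0\otimes\cdots\otimes a_i$ of a unital algebra, in which $a_1,\ldots,a_i$ are taken modulo scalars, one has the operators
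\begin{align*}
b(a_0\otimes\cdots\otimes a_i)&=\sum_{s=0}^{i-1}(-1)^sa_0\otimes\cdots\otimes a_sa_{s+1}\otimes\cdots\otimes a_i\\
&\qquad+(-1)^ia_ia_0\otimes a_1\otimes\cdots\otimes a_{i-1},\\
B(a_0\otimes\cdots\otimes a_i)&=\sum_{s=0}^i(-1)^{is}\,1\otimes a_s\otimes\cdots\otimes a_i\otimes a_0\otimes\cdots\otimes a_{s-1}.
\end{align*}
They satisfy $b^2=B^2=bB+Bb=0$.

Let $C_{i,j}(R)\subseteq C_{i,j}(L)$ be the spans of the normalized chains of monomials $a_s=t^{k_s}x^{v_s}$, $0\le s\le i$, with $\sum k_s=j$ and $\sum v_s=0$. From now on the $v_s$ denote vectors in $\Z^{4m}$. Put $\widehat C_i=\prod_jC_{i,j}(R)$. The \emph{order} of an element of $\widehat C_i$ is the least $j$ for which it has a nonzero component. On $\widehat C_i$ we form $b$ with the product $*$. Then $b=b_0+b_1+\cdots$, where $b_r$ raises $j$ by $r$. The operator $b_0$ is the Hochschild boundary of the commutative algebra $R$, and $b_0b_1=-b_1b_0$. The same formulas define operators $b_r$ for $L$.

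We use the two linear maps
\begin{align*}
h(a_0\otimes\cdots\otimes a_i)&=(k_1e_0+v_1)\wedge\cdots\wedge(k_ie_0+v_i)\in\Lambda^i(\C e_0\oplus E),\\
\beta(a_0\otimes\cdots\otimes a_i)&=(a_0*\cdots*a_i)\,v_1\wedge\cdots\wedge v_i\in\C((t))\otimes\Lambda^iE .
\end{align*}
We have $\beta b=0$, since the product $a_0*\cdots*a_i$ is the same for all terms of $b$ and the alternating sum of the wedge products vanishes. We have $\beta B=0$, since $\sum v_s=0$ forces $v_0\wedge\cdots\wedge v_i=0$. If $y$ has lowest component $y_j$, then the coefficient of $t^j$ in $\beta(y)$ is the part of $h(y_j)$ which lies in $\Lambda^iE$.

\begin{lem}\label{hkr}
For $j\ge2i+2$ the map $h$ induces an isomorphism
\[
H_i(C_{\bullet,j}(R),b_0)\cong H_i(C_{\bullet,j}(L),b_0)\cong\Lambda^i(\C e_0\oplus E).
\]
\end{lem}

\begin{proof}
Identify $e_0$ with $dt/t$, and the standard basis of $E$ with the forms $dx_r/x_r$. Then $t^jh(a_0\otimes\cdots\otimes a_i)=a_0\,da_1\wedge\cdots\wedge da_i$. So the second isomorphism is the Hochschild--Kostant--Rosenberg theorem for the smooth algebra $L$.

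We have $R\cong\C[t,X_r,Y_r]/(X_rY_r-t^2\mid 1\le r\le4m)$. The relations have pairwise coprime leading terms $X_rY_r$, so they form a quadratic Gr\"obner basis, and $R$ is a Koszul algebra \cite{PRI}. Hence its Hochschild homology is computed by a multigraded complex of $R$-modules $R\otimes K_i$, where $K_i$ is a subspace of the $i$-th tensor power of the weight one part of $R$. Hochschild homology commutes with localization, so $L\otimes K_\bullet$ computes that of $L=R[t^{-1}]$. The multidegrees occurring in $K_i$ are of the form $(i,v)$ with $|v|\le i$, and for these $t^{j-i}x^{-v}$ lies in $R$ as soon as $j\ge2i$. Thus for $j\ge 2i+2$ the two complexes coincide in multidegree $(j,0)$ up to homological degree $i+1$.
\end{proof}

The computation of $b_1$ in the next proof is a special case of Brylinski's description \cite{BRY} of the first differential of a deformation.

\begin{lem}\label{bound}
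Let $1\le k<m$ and $j\ge4k+5$. Let $y\in\widehat C_{2k}$ have order at least $j$, and assume $by=0$ and $\beta(y)=0$. Then $y=bu$ for some $u\in\widehat C_{2k+1}$ of order at least $j-1$.
\end{lem}

\begin{proof}
We first determine the map induced by $b_1$ on $\Lambda^{2k+1}E$, viewed as a subspace of the $b_0$-homology in weight $j-1$. By lemma \ref{hkr} we may compute in $L$. For $v_1,\ldots,v_{2k+1}\in\Z^{4m}$ the chain
\[
\zeta=\sum_\sigma\sgn(\sigma)\,t^{j-1}x^{-\sum v_s}\otimes x^{v_{\sigma(1)}}\otimes\cdots\otimes x^{v_{\sigma(2k+1)}}
\]
is a $b_0$-cycle with $h(\zeta)=(2k+1)!\,v_1\wedge\cdots\wedge v_{2k+1}$. As $\beta(b\zeta)=0$, the element $h(b_1\zeta)$ has no part in $\Lambda^{2k}E$. Terms containing $e_0$ arise only from the $2k$ products which do not involve the first tensor factor. Each of them gives the same contribution, and we find
\[
h(b_1\zeta)=-2k\,e_0\wedge\sum_\sigma\sgn(\sigma)\,\pi(v_{\sigma(1)},v_{\sigma(2)})\,v_{\sigma(3)}\wedge\cdots\wedge v_{\sigma(2k+1)} .
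\]
Up to a nonzero factor the induced map is therefore $\gamma\mapsto e_0\wedge\iota_\pi\gamma$, where $\iota_\pi\colon\Lambda^{2k+1}E\to\Lambda^{2k-1}E$ is the contraction with $\pi$. This contraction is surjective by the Lefschetz decomposition of $\Lambda E$, since $2k-1<2m=\frac12\dim(E)$.

Now the component $y_j$ of $y$ is a $b_0$-cycle, and $\beta(y)=0$ gives $h(y_j)\in e_0\wedge\Lambda^{2k-1}E$. By the above and lemma \ref{hkr} there are a $b_0$-cycle $u'\in C_{2k+1,j-1}(R)$ and a chain $u''\in C_{2k+1,j}(R)$ with $y_j=b_1u'+b_0u''$. Then $y-b(u'+u'')$ satisfies the hypotheses with $j+1$ in place of $j$. We repeat this step. The sum of the corrections converges in $\widehat C_{2k+1}$ to the required element $u$.
\end{proof}

\begin{prop}\label{chain}
There are normalized chains $c_1,c_3,\ldots,c_{2m-1}$ of $A^+$, with $c_i$ of degree $i$, such that
\[
\om(c_1)=1,\qquad bc_1=0,\qquad bc_{2k+1}=Bc_{2k-1}\quad(1\le k<m).
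\]
\end{prop}

\begin{proof}
We construct $c_{2k-1}\in\widehat C_{2k-1}$ of order at least $5m-k+1$, starting with the cycle $c_1=t^{5m-1}x_1^{-1}\otimes tx_1$. Suppose that $c_{2k-1}$ is given and $k<m$. Then $y=Bc_{2k-1}$ satisfies $\beta(y)=0$ and $by=-Bbc_{2k-1}=0$. As $5m-k+1\ge4k+5$, lemma \ref{bound} provides $c_{2k+1}$. Finally we project to $A^+$. Only finitely many terms survive, the projection commutes with $b$ and $B$, and $\om(c_1)=1$.
\end{proof}

\begin{rem}
The proposition says that $S^{m-1}\om\ne0$, where $S$ is Connes' periodicity operator in cyclic cohomology. For a positively graded algebra $S$ vanishes on the reduced theory, see Goodwillie \cite{GOO}. So the factor $e^{t\pi(v,w)}$, which destroys the grading by weight, is essential. A related effect in low degree is Cornulier's nilpotent Lie algebra with nonzero reduced Koszul map \cite{COR}.
\end{rem}

\subsection{Modules of small dimension}
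Let $J$ be the two-sided ideal of $U(\Lg_{m,N})$ generated by all products
\begin{equation}\label{prod}
e_{i_1j_1}(a_1)\cdots e_{i_mj_m}(a_m),
\end{equation}
where $a_s\in A$, and $(i_1,j_1,\ldots,i_m,j_m)$ is a permutation of $(1,\ldots,2m)$. We will show that $J$ annihilates all small modules and contains $z$.

\begin{lem}\label{kill}
If $V$ is a $\Lg_{m,N}$-module with $\dim(V)^2<\binom{N-2m}{m}$, then $JV=0$.
\end{lem}

\begin{proof}
Let $P$ be a product \eqref{prod}. For a subset $K=\{k_1<\cdots<k_m\}$ of $\{2m+1,\ldots,N\}$ put
\[
P_K=e_{i_1k_1}(a_1)\cdots e_{i_mk_m}(a_m),\qquad\Delta_K=\prod_{s=1}^m\ad(e_{k_sj_s}(1)).
\]
For $k,k'>2m$ and all $r,s,s'$ we have
\[
[e_{kj_s}(1),e_{i_rk'}(a)]=-\de_{kk'}e_{i_rj_s}(a),\qquad[e_{kj_s}(1),e_{i_rj_{s'}}(a)]=0 .
\]
Hence $\Delta_K(P_K)=(-1)^mP$, and $\Delta_K(P_{K'})=0$ for $K'\ne K$. By assumption some nontrivial linear combination of the $P_K$ annihilates $V$. The annihilator is stable under every $\Delta_K$, and therefore contains $P$.
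\end{proof}

Let $F$ be the unital tensor algebra of the vector space $A$. Write $\hat a$ for the generator corresponding to $a\in A$, and extend this linearly to $A^+$ by $\hat1=1$. Let $u\mapsto\ov u$ be the homomorphism $F\to A^+$ which sends $\hat a$ to $a$. Its kernel contains the elements
\[
\theta(a,a')=\hat a\,\widehat{a'}-\widehat{aa'},
\]
which vanish if $a$ or $a'$ is a scalar. Put $\Theta_0=1$ and
\[
\Theta_k(a_1,\ldots,a_{2k})=\theta(a_1,a_2)\cdots\theta(a_{2k-1},a_{2k}).
\]

\begin{lem}\label{psi}
Suppose that $z\notin J$. Then there is a linear form $\psi$ on the span of the words of length at most $2m$ in $F$ such that
\begin{itemize}
\item[(1)] $\psi([u,u'])=\om(\ov u,\ov{u'})$ for words $u,u'$ of total length at most $2m$,
\item[(2)] $\psi(\Theta_m(a_1,\ldots,a_{2m}))=0$ for all $a_1,\ldots,a_{2m}$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a linear form $\phi$ on $U(\Lg_{m,N})$ with $\phi(J)=0$ and $\phi(z)=-1$. The permutations of the indices $1,\ldots,2m$ act by automorphisms which fix $z$ and preserve $J$. By averaging we may assume that $\phi$ is invariant under them.

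Let $a=(a_1,\ldots,a_l)\in A^l$ with $2\le l\le2m$, and put $E_i=e_{i,i+1}(a_i)$, with indices modulo $l$. Let $S$ be a nonempty subset of $\{1,\ldots,l-1\}$. Multiply $E_1,\ldots,E_l$ in an order such that, for $1\le i\le l$, the factor $E_{i+1}$ stands to the left of $E_i$ if and only if $i\in S$. Such an order exists since $S\ne\emptyset$ and $l\notin S$. The product does not depend on its choice, because factors which are not cyclically adjacent commute. Denote the value of $\phi$ on this product by $\Phi(a;S)$.

We regard $i<l$ as the label of the gap between $a_i$ and $a_{i+1}$. Let $d_ia$ be the tuple in which these two entries are replaced by $a_ia_{i+1}$, the other gaps keeping their labels. For $i<l$ with $i\notin S$ we claim that
\begin{equation}\label{merge}
\Phi(a;S)=\Phi(a;S\cup\{i\})+\Phi(d_ia;S).
\end{equation}
Indeed, here $l\ge3$, so that $e_{i,i+2}(a_ia_{i+1})=E_iE_{i+1}-E_{i+1}E_i$. By the invariance of $\phi$ we may compute $\Phi(d_ia;S)$ with the matrix indices $1,\ldots,i,i+2,\ldots,l$. Substituting the commutator gives \eqref{merge}.

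We extend $\Phi$ to $S=\emptyset$ by induction on $l$. Put $\Phi(a_1;\emptyset)=\phi(e_{11}(a_1))$, and for $l\ge2$ define $\Phi(a;\emptyset)$ by \eqref{merge} with $i=1$. Then \eqref{merge} holds for $S=\emptyset$ and $1<i<l$ as well, since by induction
\begin{align*}
\Phi(a;\emptyset)&=\Phi(a;\{1,i\})+\Phi(d_ia;\{1\})+\Phi(d_1a;\{i\})+\Phi(d_1d_ia;\emptyset)\\
&=\Phi(a;\{i\})+\Phi(d_ia;\emptyset).
\end{align*}
Set $\psi(1)=0$ and $\psi(\hat a_1\cdots\hat a_l)=\Phi(a;\emptyset)$. Repeated use of \eqref{merge} gives
\begin{align*}
\psi(\Theta_m(a_1,\ldots,a_{2m}))&=\Phi(a;\{1,3,\ldots,2m-1\})\\
&=\phi(E_2E_4\cdots E_{2m}\,E_1E_3\cdots E_{2m-1})=0,
\end{align*}
because $E_1E_3\cdots E_{2m-1}\in J$. This is (2).

For (1) we first show that $\psi([\hat a_1,\hat a_2\cdots\hat a_l])=\om(a_1,a_2\cdots a_l)$. Let $a'=(a_2,\ldots,a_l,a_1)$. For $l\ge3$ the invariance of $\phi$ gives $\Phi(a;\{2\})=\Phi(a';\{1\})$. By \eqref{merge}, the difference $\Phi(a;\emptyset)-\Phi(a';\emptyset)$ is therefore unchanged when $a_2,a_3$ are replaced by $a_2a_3$. This reduces us to $l=2$, where the difference equals
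\[
\phi(e_{11}(a_1a_2-a_2a_1))-\phi([e_{12}(a_1),e_{21}(a_2)])=\om(a_1,a_2).
\]
The general case follows by induction on the length of $u$, using \eqref{cyc} and $[\hat au,u']=[\hat a,uu']+[u,u'\hat a]$.
\end{proof}

The following argument is the usual passage from traces on powers of an ideal to cyclic cocycles, see Quillen \cite{QUI}.

\begin{prop}\label{large}
We have $z\in J$. Consequently
\[
\mu(\Lg_{m,N})^2\ge\binom{N-2m}{m}.
\]
\end{prop}

\begin{proof}
Suppose that $z\notin J$, and let $\psi$ be as in lemma \ref{psi}. Define linear forms $\psi_k$ for $0\le k<m$, and $\chi_k$ for $1\le k\le m$, on the normalized chains of $A^+$ by
\begin{align*}
\psi_k(a_0\otimes\cdots\otimes a_{2k})&=\psi\bigl(\hat a_0\Theta_k(a_1,\ldots,a_{2k})\bigr),\\
\chi_k(a_1\otimes\cdots\otimes a_{2k})&=\psi\bigl(\Theta_k(a_1,\ldots,a_{2k})-\Theta_k(a_{2k},a_1,\ldots,a_{2k-1})\bigr).
\end{align*}
Then $\chi_m=0$ by (2). By (1), the number $\psi(\Theta_k(a_1,\ldots,a_{2k}))$ does not change if the arguments are rotated by two places. Hence $\psi_kB=k\chi_k$ for $1\le k<m$.

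The identity $\theta(a_1,a_2a_3)-\theta(a_1a_2,a_3)=\theta(a_1,a_2)\hat a_3-\hat a_1\theta(a_2,a_3)$ gives, by telescoping,
\begin{multline*}
\sum_{i=1}^{2k}(-1)^i\Theta_k(a_1,\ldots,a_ia_{i+1},\ldots,a_{2k+1})\\
=\Theta_k(a_1,\ldots,a_{2k})\hat a_{2k+1}-\hat a_1\Theta_k(a_2,\ldots,a_{2k+1}).
\end{multline*}
Inserting this into the formula for $b$ we obtain
\[
(\psi_kb+\chi_{k+1})(a_0\otimes\cdots\otimes a_{2k+1})=\psi\bigl([\hat a_0\Theta_k(a_1,\ldots,a_{2k}),\hat a_{2k+1}]\bigr).
\]
By (1) this means $\psi_0b=\om-\chi_1$, and $\psi_kb=-\chi_{k+1}$ for $1\le k<m$. For the chains of proposition \ref{chain} it follows that $\chi_1(c_1)=1$ and
\[
\chi_{k+1}(c_{2k+1})=-\psi_k(bc_{2k+1})=-\psi_k(Bc_{2k-1})=-k\chi_k(c_{2k-1}).
\]
So $\chi_m(c_{2m-1})=(-1)^{m-1}(m-1)!$, which contradicts $\chi_m=0$. Thus $z\in J$, and the modules of lemma \ref{kill} are not faithful.
\end{proof}

\section{Applications}

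\subsection{A subexponential bound for all Lie algebras}

\begin{thm}\label{upper}
There is an absolute constant $C$ such that every Lie algebra $\Lg$ with nilradical $\Ln$ and solvable radical of dimension $r\ge1$ satisfies
\[
\mu(\Lg)\le\mu(\Lg/\Ln)+\exp(Cr^{3/4}).
\]
\end{thm}

\begin{proof}
By Neretin's construction \cite{NER}, in the form of \cite[Corollary 4.2]{BM}, the Lie algebra $\Lg$ embeds into a semidirect product $(\Lg/\Ln)\ltimes\Lh$ with $\Lh$ nilpotent of dimension $r$. The latter embeds into $(\Lg/\Ln)\oplus(\Der(\Lh)\ltimes\Lh)$. Now apply proposition \ref{quot}.
\end{proof}

The Lie algebra $\Lg/\Ln$ is reductive, so that $\mu(\Lg/\Ln)\le\dim(\Lg/\Ln)$ by \cite[Proposition 2.12]{BM}. Hence $\log\mu(\Lg)=O(n^{3/4})$ for all Lie algebras of dimension $n$.

\subsection{Nilpotent Lie algebras of given class}

\begin{thm}\label{lower}
There is an $n_0$ with the following property. For every integer $n\ge n_0$ and every real $c$ with $1\le c\le\log_2n$, there is a nilpotent Lie algebra $\Lg$ of dimension $n$ and class at most $c$, with rational structure constants, such that
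\[
\mu(\Lg)\ge n^{c/300}.
\]
In particular, $\mu(\Lg)$ is not bounded by any polynomial in $\dim(\Lg)$.
\end{thm}

\begin{proof}
For $c\le150$ the abelian Lie algebra will do, since $\mu(\Lg)\ge\sqrt n$. For $c>150$ put $m=\lfloor c/26\rfloor$ and $N=\lfloor n^{1/4}\rfloor$. Then $m\ge c/32$, $10m+1\le c$ and $2^{13m}N^2\le n$. As $m\le\log_2n$, we have $(N-2m)/m\ge n^{2/9}$ for all large $n$, uniformly in $c$. By lemma \ref{size} we can add an abelian summand to $\Lg_{m,N}$ so as to obtain a Lie algebra $\Lg$ of dimension $n$ and class at most $c$. Proposition \ref{large} gives
\[
\mu(\Lg)\ge\Bigl(\frac{N-2m}{m}\Bigr)^{m/2}\ge n^{m/9}\ge n^{c/300}. \qedhere
\]
\end{proof}

Let $M(n,c)$ be the maximum of $\mu$ on the nilpotent Lie algebras of dimension $n$ and class at most $c$. For $n\ge4$ and $c\ge2$ we have $M(n,c)\le\binom{n+c}{c}\le n^c$ by \cite{GRA}, and clearly $M(n,1)\le n$. So $\log M(n,c)$ is determined up to a constant factor in the range of the theorem.

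\begin{cor}
For $n\ge n_0$ and all integers $1\le c\le\log_2n$ we have
\[
n^{c/300}\le M(n,c)\le n^c .
\]
\end{cor}

\subsection{Nilpotent groups}
A finitely generated torsion-free nilpotent group embeds into a group $UT_d(\Z)$ of unitriangular matrices. Gul and Wei{\ss} \cite{GW} showed that Nickel's algorithm for computing such an embedding does not always keep $d$ polynomial in the Hirsch length. In fact no algorithm can do so.

\begin{cor}
For every $n\ge n_0$ there is a finitely generated torsion-free nilpotent group of Hirsch length $n$ which does not embed into $UT_d(\Z)$ for any $d<n^{(\log_2n)/300}$.
\end{cor}

\begin{proof}
Take $\Lg$ as in theorem \ref{lower} with $c=\log_2n$. By the Malcev correspondence, its rational form is the Lie algebra of a finitely generated torsion-free nilpotent group of Hirsch length $n$. An embedding of this group into $UT_d(\Z)$ induces a faithful $\Lg$-module of dimension $d$.
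\end{proof}

Finally, let $M(n)$ be the maximum of $\mu$ on all Lie algebras of dimension $n$. Theorems \ref{upper} and \ref{lower} give positive constants $C_1,C_2$ with
\[
C_1(\log n)^2\le\log M(n)\le C_2\,n^{3/4}
\]
for large $n$. We have not been able to determine the true order of $\log M(n)$.

\begin{prob*}
Is $M(n)\le n^{O(\log n)}$?
\end{prob*}

\end{document}
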